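\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calE}{\mathcal E}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Path-by-path uniqueness for stochastic transport equations with $L^2_{\loc}$ vector fields}
\author{Claude}
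\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf MSC2020 subject classification:} 60H15, 60H10, 35Q49, 35R60.

\begin{abstract}
We prove that, for almost every Brownian path, the stochastic transport equation with a drift in $L^2_{\loc}$ has exactly one bounded weak solution for each bounded initial datum. Besides square integrability, only the classical growth condition and an upper bound on the divergence are needed. The solution is renormalized and is transported along characteristics, and the exponent $2$ cannot be lowered. We also prove that an SDE with additive Brownian noise and an arbitrary Borel drift has at most one solution along which the drift is square integrable, and that such a solution is always strong.
\end{abstract}

\section{Introduction}

Bounded solutions of the transport equation
\[
\partial_t u+b(t,x)\cdot\nabla u=0
\]
are unique, under bounds on the divergence and on the growth of $b$, when $b$ has one spatial derivative. The derivative may be understood in the Sobolev sense, by DiPerna and Lions \cite{DL}, or in the BV sense, by Ambrosio \cite{Amb}. Without it, uniqueness fails even for bounded divergence-free fields \cite{Aiz,Dep}.

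\medskip
Noise changes this picture. Let $B$ be a Brownian motion in $\R^d$, and consider on $[0,T]\times\R^d$ the Stratonovich equation
\begin{equation}\label{STE}
du+b\cdot\nabla u\,dt+\nabla u\circ dB_t=0,\qquad u|_{t=0}=u_0,
\end{equation}
together with its characteristics
\begin{equation}\label{SDE}
X_t=x+\int_0^t b(s,X_s)\,ds+B_t .
\end{equation}
Flandoli, Gubinelli and Priola \cite{FGP} proved well-posedness of \eqref{STE} for H\"older drifts. Extending the work of Zvonkin \cite{Zv} and Veretennikov \cite{Ver}, Krylov and R\"ockner \cite{KR} constructed strong solutions of \eqref{SDE} under the condition
\begin{equation}\label{LPS}
b\in L^q([0,T];L^p(\R^d)),\qquad \frac dp+\frac2q<1,
\end{equation}
and \eqref{STE} was studied in this class in \cite{FF}. Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} reached the case of equality in \eqref{LPS}. When both $b$ and $\dive b$ satisfy such a condition they proved \emph{path-by-path} uniqueness: for almost every path of $B$, the resulting deterministic equation has only one solution. For \eqref{SDE} with a bounded drift, uniqueness of this kind is due to Davie \cite{Dav}. Strong solutions for critical drifts, including Morrey and form-bounded ones, are constructed in \cite{RZ,KM,Kry,LuoZ}.

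\medskip
The space $L^2_{\loc}([0,T]\times\R^d)$, which is the natural one for the velocity of a fluid, is supercritical for the parabolic scaling in every dimension. Fedrizzi, Neves and Olivera \cite[Theorem 4.2]{FNO} proved uniqueness for \eqref{STE} when $b$ lies in this space, has bounded divergence and grows at most linearly. Their theorem concerns \emph{quasiregular} solutions. These are adapted to the filtration generated by $B$, and $\E[uF]$ is required to belong to $L^2_tH^1_x\cap C_tL^2_x$ for every stochastic exponential $F$. The proof applies the parabolic theory of Le Bris and Lions \cite{LBL} to $\E[uF]$; a related argument by Wiener chaos appears in \cite{Mau}.

For divergence-free fields on the torus, the $L^2_tH^1_x$ regularity of bounded solutions of the parabolic equation is now known to be automatic, see \cite{BCC}. The restriction on the filtration is more serious. The expectations $\E[uF]$ only determine the conditional expectation of $u$ given $B$. They do not tell us whether $u$ is a function of $B$, whether $u^2$ is again a solution, or whether the characteristics are determined by the noise. As far as we know, these questions have remained open for $L^2$ drifts. The available results for supercritical drifts either concern laws \cite{HZ,GP} or use Sobolev regularity of $b$ \cite{AtF,Gal}. Moreover, recent examples with divergence-free drifts show that uniqueness in law may hold while no strong solution exists \cite{HR,LuoZ}.

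\medskip
The main purpose of this paper is to settle these questions. We prove the following.
\begin{itemize}
\item If $b\in L^2_{\loc}$ satisfies the classical growth condition and $\dive b\in L^1_{\loc}$ is bounded \emph{from above} by an integrable function of time, then \eqref{STE} has path-by-path uniqueness among \emph{all} bounded weak solutions (Theorem \ref{main}). Neither regularity in mean nor adaptedness is required, and the exceptional set does not depend on $u_0$.
\item The solution is renormalized, is given by the method of characteristics, and is the strong limit of the solutions of the regularized problems (Theorem \ref{repr}).
\item The exponent is optimal. For a divergence-free field belonging to $L^p_tL^\infty_x$ for all $p<2$, uniqueness fails even among adapted solutions (Proposition \ref{sharp}).
\item For \emph{any} Borel drift and \emph{any} starting point, pathwise uniqueness holds for \eqref{SDE} among solutions with $\int_0^T|b(t,X_t)|^2dt<\infty$ almost surely, and all such solutions are strong (Theorem \ref{thmSDE}).
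\end{itemize}
The first two statements follow from a stability theorem for the characteristics (Theorem \ref{lagr}), whose only hypothesis is $b\in L^2_{\loc}$.

\medskip
The proof rests on a truncation. We write $b$, up to a small error, as $a+\beta$ with $\beta$ small in $L^2$. We then multiply $\beta$ by a cutoff $\chi$ with three properties: most Brownian paths never leave $\{\chi=1\}$, the gradient of $\chi$ is in $L^2$, and the flow of $a+\chi\beta$ has a Jacobian matrix with bounded second moments. The cutoff is obtained from a nonlinear version of Zvonkin's equation, in which the drift is switched off wherever the gradient of the solution is large. A non-adapted trajectory may well enter $\{\chi<1\}$. However, if it is at distance $z$ from a trajectory that stays in $\{\chi=1\}$, the discarded part of the drift is at most $z$ times a product of $L^2$ functions. Gr\"onwall's lemma then applies.

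Several ingredients are borrowed. The use of maximal functions to compare trajectories is due to Crippa and De Lellis \cite{CDL}, and the forward--backward martingale decomposition to Lyons and Zheng \cite{LZ}. Reducing a potential to a bounded one by removing a set of small capacity is classical for Dirichlet forms \cite{AM}. The smoothing in the proof of Theorem \ref{main} is the one used for the superposition principle \cite{Amb}. The parabolic system for moments of derivatives in Section \ref{secSDE} comes from \cite{BFGM}.

\medskip
Section \ref{secdef} contains the hypotheses and the notions of solution, and Section \ref{secex} the existence result. Uniqueness, its consequences and its optimality are proved in Section \ref{secun}. Section \ref{secSDE} is devoted to equation \eqref{SDE}. Some auxiliary estimates are collected in the Appendix.

\section{Definition of weak solutions}\label{secdef}

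We work on a filtered probability space $(\Omega,\calF,\calF_t,\PP)$ satisfying the usual conditions and carrying an $\calF_t$-Brownian motion $B$ with continuous paths. The filtration may be larger than the one generated by $B$. The drift is a Borel map $b:[0,T]\times\R^d\to\R^d$, and $u_0\in L^\infty(\R^d)$.

\begin{hypothesis}\label{H1}
We have $b\in L^2_{\loc}([0,T]\times\R^d)$, $\dive b\in L^1_{\loc}([0,T]\times\R^d)$ and
\[
\dive b(t,x)\le\gamma(t)\qquad\text{for some nonnegative }\gamma\in L^1(0,T).
\]
We set $\Gamma=\int_0^T\gamma\,dt$.
\end{hypothesis}

\begin{hypothesis}\label{H2}
There are nonnegative $g_1\in L^1([0,T]\times\R^d)$ and $g_2\in L^1(0,T)$ such that
\[
|b(t,x)|\le(1+|x|)\big(g_1(t,x)+g_2(t)\big).
\]
We call $\|g_1\|_{L^1}+\|g_2\|_{L^1}$ a growth bound for $b$.
\end{hypothesis}

Both are implied by Hypotheses 2.1 and 2.2 of \cite{FNO}.

\medskip
We write $D_R$ for the closed ball of radius $R$ centred at the origin, $Q_R=[0,T]\times D_R$, and $\|\cdot\|_2$ for the norm of $L^2([0,T]\times\R^d)$. Tensors carry the Euclidean norm, $(\nabla\phi)_{ik}=\partial_k\phi^i$, and $|A|$ is the Lebesgue measure of a set $A$. We put
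\[
\calL=\partial_t+\tfrac12\Delta,\qquad W^{t,y}_r=y+B_r-B_t,
\]
and denote by $p_t$ the density of $B_t$. Constants $C_d$ depend only on $d$. A map $F$ has \emph{compression at most $L$} if $\int f\circ F\,dx\le L\int f\,dx$ for all $f\ge0$. The \emph{flow} of a regular field $c$ is the solution of
\[
\Phi_{s,t}(x)=x+\int_s^t c(r,\Phi_{s,r}(x))\,dr+B_t-B_s .
\]
It is defined for every $\omega$ by solving an ODE, with $s$ and $t$ in either order.

For fixed $\omega$ let $\tilde f(t,x)=f(t,x+B_t(\omega))$. Formally, this change of frame removes the noise from \eqref{STE}.

\begin{definition}\label{defpath}
A function $u\in L^\infty([0,T]\times\R^d)$ is a weak solution of \eqref{STE} along $\omega$ if, for every $\vp\in C_c^\infty(\R^d)$ and almost every $t$,
\begin{equation}\label{pathweak}
\int\tilde u(t)\vp\,dx=\int u_0\vp\,dx+\int_0^t\!\!\int\tilde u\,\big(\tilde b\cdot\nabla\vp+\vp\dive\tilde b\big)\,dx\,ds .
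\end{equation}
\end{definition}

We always use the weakly-$*$ continuous representative, for which \eqref{pathweak} holds for every $t$.

\begin{definition}\label{defito}
A process $u\in L^\infty(\Omega\times[0,T]\times\R^d)$ is an adapted weak solution of \eqref{STE} if, for every $\vp\in C_c^\infty(\R^d)$, the process $\int u(t)\vp\,dx$ has a continuous $\calF_t$-adapted modification and
\begin{align*}
\int u(t)\vp\,dx={}&\int u_0\vp\,dx+\int_0^t\!\!\int u\,\big(b\cdot\nabla\vp+\vp\dive b+\tfrac12\Delta\vp\big)\,dx\,ds\\
&+\int_0^t\Big(\int u\,\nabla\vp\,dx\Big)\cdot dB_s .
\end{align*}
\end{definition}

The quasiregular solutions of \cite{FNO} are adapted weak solutions. The link between the two definitions is standard (compare \cite{BFGM}).

\begin{lemma}\label{link}
A bounded adapted process $u$ is an adapted weak solution if and only if it is a weak solution along almost every $\omega$.
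\end{lemma}

\begin{proof}
Let $u$ be an adapted weak solution and put $\partial=\nabla_x+\nabla_y$. For $\Theta(x,y)=\vp(x)\psi(y)$, It\^o's product rule gives
\[
d\int u\,\Theta\,dx=\int u\,\big(b\cdot\nabla_x\Theta+\Theta\dive b+\tfrac12\,\partial\cdot\partial\,\Theta\big)\,dx\,dt+\Big(\int u\,\partial\Theta\,dx\Big)\cdot dB_t,
\]
where $\Theta$ is evaluated at $(x,B_t)$. By linearity, density and stopping, this extends to $\Theta=\vp(x-y)$. For that choice $\partial\Theta=0$, and we obtain \eqref{pathweak}. A countable dense family of test functions gives a single null set. The converse is the same computation, starting from \eqref{pathweak} and taking $\Theta=\vp(x+y)$.
\end{proof}

\section{Existence of weak solutions}\label{secex}

Assume Hypotheses \ref{H1} and \ref{H2}. Extend $b$ by zero in time and let $b^n$ be its standard space-time mollifications. These fields are smooth, grow at most linearly and have a common growth bound. Moreover $b^n\to b$ in $L^2_{\loc}$ and $\dive b^n\to\dive b$ in $L^1_{\loc}$. Let $X^n_{s,t}$ be the flow of $b^n$. For $s\le t$ we have $\det\nabla X^n_{s,t}\le e^\Gamma$, so the backward map $X^n_{t,s}$ has compression at most $e^\Gamma$. Set
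\[
u^n(t)=u_0\circ X^n_{t,0}.
\]

\begin{theorem}\label{exist}
For every $\omega$, each subsequence of $(u^n)$ has a further subsequence that converges weakly-$*$, for every $t$, to a weak solution along $\omega$. The same holds when the datum is prescribed at a time $s>0$.
\end{theorem}

\begin{proof}
The function $\tilde u^n$ is bounded by $\|u_0\|_\infty$ and satisfies \eqref{pathweak} with $\tilde b^n$ in place of $\tilde b$. Since $\tilde b^n$ and $\dive\tilde b^n$ converge in $L^1_{\loc}$, the functions $t\mapsto\int\tilde u^n(t)\vp\,dx$ are equicontinuous. The Arzel\`a--Ascoli theorem gives the subsequence, and the same convergence lets us pass to the limit in \eqref{pathweak}.
\end{proof}

The growth condition enters the uniqueness proof through the following standard bound. Note that $\tilde b$ and $\tilde b^n$ have a growth bound depending only on that of $b$ and on $\sup_t|B_t|$.

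\begin{lemma}\label{confine}
Let $(y_s)_{s\in[0,t]}$ be a measurable family of solutions of $\dot y=c(s,y)$, indexed by a measure space $(\Xi,\mu)$, where $c$ has growth bound $A$. Suppose that $(y_s)_\#\mu\le L\,dx$ for all $s$, and that $y_0$ or $y_t$ takes its values in $D_{R_0}$. Then
\[
\mu\Big(\sup_{s\le t}|y_s|\ge R\Big)\le\frac{C(d,A,L,R_0)}{\log(1+R)} .
\]
\end{lemma}

\begin{proof}
We have $\mu(\Xi)\le L|D_{R_0}|$ and
\[
\sup_{s\le t}\log(1+|y_s|)\le\log(1+R_0)+\int_0^t\big(g_1(s,y_s)+g_2(s)\big)\,ds .
\]
Integrate with respect to $\mu$ and use Markov's inequality.
\end{proof}

\section{Uniqueness}\label{secun}

We begin with the key lemma. Its point is that the constant in (iii) does not depend on $\beta$, while those in (i) and (ii) do not depend on $a$.

\begin{lemma}\label{trunc}
Let $a,\beta\in C_c^\infty(\R^{1+d};\R^d)$. There is a deterministic function $\chi:[0,T]\times\R^d\to[0,1]$, smooth with bounded derivatives on each strip of a finite partition of $[0,T]$, such that:
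\begin{itemize}
\item[(i)] $\|\nabla\chi\|_2\le C_d\|\beta\|_2$;
\item[(ii)] $\displaystyle\int_{\R^d}\PP\big(\chi(t,x+B_t)<1\text{ for some }t\in[0,T]\big)\,dx\le C_d\|\beta\|_2^2$;
\item[(iii)] if $\Phi$ is the flow of $a+\chi\beta$ and $J(t,y)=\sup_{r\in[t,T]}|\nabla\Phi_{t,r}(y)|$, then $\E J(t,y)^2\le C_a$ for all $(t,y)$, where $C_a$ depends only on $d$, $T$ and $\sup|a|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eps>0$ be a small constant depending only on $d$. Divide $[0,T]$ into equal intervals $I=[s_0,s_1]$, as few as possible, with $|I|\sup|a|^2\le\eps^2$. It suffices to construct $\chi$ on each of them, with $[0,T]$ replaced by $I$ and with the constant $C_d$ in (iii). Indeed, the square of (i) and the bound (ii) add up over the intervals, because $x+B_t$ has Lebesgue law under $dx\otimes\PP$. The bounds (iii) multiply, by the chain rule and the independence of the increments of $B$.

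In this proof $\|\cdot\|_2$ is the norm of $L^2(I\times\R^d)$, and
\[
[f]^2=\sup_{(t,y)\in I\times\R^d}\E\int_t^{s_1}|f|^2(r,W^{t,y}_r)\,dr .
\]
Thus $[a]\le\eps$. Fix a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$.

\medskip
{\it Step 1: A first cutoff.} Define
\[
h(t,y)=\E\exp\Big(-\eps^{-2}\int_t^{s_1}|\beta|^2(r,W^{t,y}_r)\,dr\Big),\qquad g=1-h,\qquad\chi_1=\psi(g).
\]
By the Feynman--Kac formula, $\calL g=-\eps^{-2}|\beta|^2h$ and $g(s_1)=0$. Hence
\begin{equation}\label{gpot}
\eps^{-2}\,\E\int_t^{s_1}(|\beta|^2h)(r,W^{t,y}_r)\,dr=g(t,y)\le1 .
\end{equation}
Since $\chi_1^2\le2h$, it follows that $[\chi_1\beta]^2\le2\eps^2$. Multiplying the equation by $g$ and integrating gives $\|\nabla g\|_2^2\le2\eps^{-2}\|\beta\|_2^2$, so $\chi_1$ satisfies (i). The process $g(t,x+B_t)$ is a nonnegative supermartingale. By the maximal inequality and \eqref{gpot},
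\[
\int\PP\Big(\sup_{t\in I}g(t,x+B_t)>\tfrac14\Big)dx\le4\int g(s_0,x)\,dx\le4\eps^{-2}\|\beta\|_2^2,
\]
so $\chi_1$ satisfies (ii).

\medskip
{\it Step 2: A nonlinear Zvonkin equation.} Let $\phi_1,\phi_2:I\times\R^d\to\R^d$ vanish at time $s_1$ and solve, with $\phi=\phi_1+\phi_2$,
\begin{equation}\label{system}
\begin{aligned}
\calL\phi_1&=-f_1,& f_1&=(\Id+\nabla\phi)\,a,\\
\calL\phi_2&=-f_2,& f_2&=(\Id+\nabla\phi)\,\chi_1\,\psi\big(8|\nabla\phi_2|^2\big)\,\beta .
\end{aligned}
\end{equation}
The right-hand sides are smooth, compactly supported in $x$, and grow at most linearly in $(\nabla\phi_1,\nabla\phi_2)$. A contraction argument in $C_b^1$ for the mild formulation gives a local solution. The bound $\|\nabla p_t\|_{L^1}\le C_dt^{-1/2}$ and the singular Gr\"onwall lemma extend it to all of $I$. Differentiating the equations shows that the solution is smooth, and it has Gaussian decay together with its derivatives. We define
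\[
w=\nabla\phi_2,\qquad\chi_2=\psi(8|w|^2),\qquad\chi=\chi_1\chi_2,\qquad c=a+\chi\beta .
\]

On the relatively open set $\{|w|>\frac14\}$ the function $f_2$ vanishes identically. There $\calL w=0$, and so $\calL|w|^2=|\nabla w|^2\ge0$. As $w$ vanishes at time $s_1$ and at infinity, the maximum principle shows that this set is empty. Thus $|\nabla\phi_2|\le\frac14$. The first equation now gives
\[
\|\nabla\phi_1\|_\infty\le C_d|I|^{1/2}\|f_1\|_\infty\le C_d\,\eps\big(\tfrac54+\|\nabla\phi_1\|_\infty\big),
\]
so $|\nabla\phi_1|\le\frac14$ if $\eps$ is small. We have obtained
\begin{equation}\label{zvon}
\calL\phi+(\Id+\nabla\phi)\,c=0,\qquad|\nabla\phi|\le\tfrac12,\qquad[c]\le3\eps .
\end{equation}

\medskip
{\it Step 3: Proof of (i) and (ii).} It remains to treat the factor $\chi_2$. Multiplying the equation for $\phi_2$ by $\Delta\phi_2$ gives
\[
\|\nabla w\|_2\le2\|f_2\|_2\le3\|\beta\|_2 ,
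\]
which proves (i). With $W_t=x+B_t$, It\^o's formula reads
\[
w(t,W_t)=\int_t^{s_1}\nabla f_2(r,W_r)\,dr-\sum_k\int_t^{s_1}\partial_kw(r,W_r)\,dB^k_r .
\]
By Lemma \ref{LZ} and Doob's inequality,
\[
\int\E\sup_{t\in I}|w(t,x+B_t)|^2\,dx\le C_d\big(\|f_2\|_2^2+\|\nabla w\|_2^2\big)\le C_d\|\beta\|_2^2 .
\]
Since $\chi_2<1$ implies $|w|^2>1/32$, this proves (ii).

\medskip
{\it Step 4: Proof of (iii).} Lemma \ref{gauss} and \eqref{zvon} give $[\nabla^2\phi]\le\sqrt8\cdot\frac32[c]\le13\eps$. Fix $(t,y)$, write $\Phi_r=\Phi_{t,r}(y)$ and $W_r=W^{t,y}_r$, and set
\[
A_r=\int_t^r|\nabla^2\phi|^2(s,\Phi_s)\,ds .
\]
The Girsanov density of $\Phi$ with respect to $W$ has second moment at most $(\E\exp(6\int_t^{s_1}|c|^2(r,W_r)dr))^{1/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{tools}(a), for small $\eps$,
\[
\E e^{24A_{s_1}}\le\Big(\E e^{48\int_t^{s_1}|\nabla^2\phi|^2(r,W_r)dr}\Big)^{1/2}\Big(\E e^{6\int_t^{s_1}|c|^2(r,W_r)dr}\Big)^{1/4}\le2 .
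\]

For a unit vector $\xi$ let $\xi_r=\nabla\Phi_{t,r}(y)\xi$ and $M_r=(\Id+\nabla\phi(r,\Phi_r))\xi_r$, so that $|\xi_r|\le2|M_r|$. Differentiating \eqref{zvon} gives $(\calL+c\cdot\nabla)\nabla\phi=-(\Id+\nabla\phi)\nabla c$. As $\dot\xi_r=\nabla c(r,\Phi_r)\,\xi_r$, the drift terms in It\^o's formula cancel:
\[
dM_r=\sum_k\partial_k\nabla\phi(r,\Phi_r)\,\xi_r\,dB^k_r .
\]
So $M$ is a bounded martingale whose total quadratic variation satisfies $d\langle M\rangle\le4|M|^2dA$. The drift of $|M|^4$ is at most $6|M|^2d\langle M\rangle$, hence $e^{-24A}|M|^4$ is a supermartingale. Therefore
\[
\E|M_{s_1}|^2\le\big(\E\,e^{-24A_{s_1}}|M_{s_1}|^4\big)^{1/2}\big(\E\,e^{24A_{s_1}}\big)^{1/2}\le\tfrac94\sqrt2 .
\]
Doob's inequality now bounds $\E\sup_{r\in[t,s_1]}|\xi_r|^2$ by an absolute constant. Summing over an orthonormal basis gives (iii).
\end{proof}

We next compare approximate solutions of \eqref{SDE} for a fixed path of the noise. They may depend on that path in an arbitrary way.

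\begin{definition}\label{defseq}
Fix $\omega$ and positive integers $R,L$. An $(R,L)$-sequence along $\omega$ is a sequence of Borel maps $Y^j:D_R\to C([0,T];\R^d)$ and $\tau^j:D_R\to[0,T]$ such that, for $t\le\tau^j(x)$,
\[
Y^j_t(x)=x+\int_0^t\big(b(s,Y^j_s(x))+e^j_s(x)\big)\,ds+B_t(\omega)\in D_R,
\]
where $\int_{D_R}\int_0^{\tau^j(x)}|e^j_t(x)|^2\,dt\,dx\to0$, and such that
\begin{equation}\label{compr}
\int_{D_R}\int_0^{\tau^j(x)}f(t,Y^j_t(x))\,dt\,dx\le L\int_{Q_R}f\,dx\,dt\qquad\text{for all Borel }f\ge0 .
\end{equation}
\end{definition}

\begin{theorem}\label{lagr}
Assume only that $b\in L^2_{\loc}([0,T]\times\R^d)$. There is an event $\Omega_1$ of probability one such that, for all $\omega\in\Omega_1$, all $R,L$, and any two $(R,L)$-sequences $(Y^j,\tau^j)$ and $(\bar Y^j,\bar\tau^j)$ along $\omega$,
\[
\sup_{t\le\tau^j\wedge\bar\tau^j}|Y^j_t-\bar Y^j_t|\to0\qquad\text{in measure on }D_R .
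\]
\end{theorem}

\begin{proof}
{\it Step 0: Reduction.} We may fix $R,L$ and assume that $b=0$ outside $Q_R$. Given $\kappa\in(0,1)$, we shall construct a flow $\Phi$ and a random variable $S\ge0$ with $\E S\le\kappa$ such that, for every $\omega$ and every $(R,L)$-sequence along $\omega$,
\begin{equation}\label{claim}
\limsup_{j\to\infty}\Big|\Big\{x\in D_R:\ \sup_{t\le\tau^j(x)}|Y^j_t(x)-\Phi_{0,t}(x)|>\kappa\Big\}\Big|\le S(\omega).
\end{equation}
For $\kappa=2^{-i}$ the corresponding variables $S_i$ tend to zero almost surely. On that event the theorem follows from the triangle inequality.

\medskip
{\it Step 1: The reference flow.} Let $K>4$, $k\ge1$ and $0<\delta\le\sigma\le1$ be parameters. Take $a,\beta\in C_c^\infty$ with
\[
\|b-a\|_2\le\sigma,\qquad\|b-a-\beta\|_2\le\delta,
\]
so that $\|\beta\|_2\le2\sigma$. Let $\chi,\Phi,J$ be given by Lemma \ref{trunc}, and write $c=a+\chi\beta$ and $\Phi_t=\Phi_{0,t}(x)$. By Lemma \ref{tools}(d) and property (i), there is a deterministic function $m\ge0$ with
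\begin{equation}\label{haj}
|\chi(t,y)-\chi(t,z)|\le|y-z|\,\big(m(t,y)+m(t,z)\big),\qquad\|m\|_2\le C_d\,\sigma .
\end{equation}

Let $\theta(x)$ be the first time at which $\int_0^t|c|^2(s,\Phi_s)\,ds=K$, or $T$ if there is none. Let $G=G(\omega)$ be the set of $x\in D_R$ such that
\[
\chi(t,\Phi_t)=1\ \text{ for all }t\le\theta,\qquad\int_0^\theta(|\beta|^2+m^2)(t,\Phi_t)\,dt\le1 .
\]
Consider the set $\mathcal A$ of paths that violate one of these two conditions on $[0,T]$. By (ii) and Markov's inequality, $\int\PP(x+B\in\mathcal A)\,dx\le C_d\sigma^2$. Apply Lemma \ref{tools}(b) to the process $x+\int_0^{t\wedge\theta}c(s,\Phi_s)\,ds+B_t$, which equals $\Phi_t$ up to time $\theta$. We obtain
\begin{equation}\label{G}
\E\,|D_R\setminus G|\le C_d\,e^{K/2}|D_R|^{1/2}\sigma .
\end{equation}

\medskip
{\it Step 2: The Gr\"onwall estimate.} Fix $\omega$ and an $(R,L)$-sequence, and drop the index $j$. Put $Z_t=Y_t(x)-\Phi_t$. For $r\le\tau$, Lemma \ref{tools}(c) gives
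\[
|Z_r|\le\int_0^rJ(t,Y_t)\Big(|e_t|+|b-a-\beta|(t,Y_t)+\big((1-\chi)|\beta|\big)(t,Y_t)\Big)dt .
\]
If $x\in G$ and $t\le\theta$, then by \eqref{haj}
\[
1-\chi(t,Y_t)=\chi(t,\Phi_t)-\chi(t,Y_t)\le|Z_t|\,\big(m(t,\Phi_t)+m(t,Y_t)\big).
\]
Gr\"onwall's lemma and the Cauchy--Schwarz inequality yield
\begin{equation}\label{gron}
\sup_{t\le\tau\wedge\theta}|Z_t|\le F(x)\,e^{H(x)}\qquad(x\in G),
\end{equation}
where
\begin{align*}
F(x)&=\int_0^\tau J(t,Y_t)\big(|e_t|+|b-a-\beta|(t,Y_t)\big)\,dt,\\
H(x)&=\Big(\int_0^\tau|J\beta|^2(t,Y_t)\,dt\Big)^{1/2}\Big(1+\Big(\int_0^\tau m^2(t,Y_t)\,dt\Big)^{1/2}\Big).
\end{align*}

\medskip
{\it Step 3: Removal of the stopping time.} Let $\kappa'=\kappa/(1+\sqrt T\sup|\nabla a|)$, and suppose that
\begin{equation}\label{good}
x\in G,\qquad\int_0^\tau|a|^2(t,Y_t)\,dt<(\sqrt K-2)^2,\qquad H(x)\le k,\qquad F(x)\le\kappa'e^{-k}.
\end{equation}
By \eqref{gron}, $|Z|\le\kappa'$ on $[0,\tau\wedge\theta]$. In the norm of $L^2(0,\tau\wedge\theta)$ we then have
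\[
\|c(\cdot,\Phi)\|\le\|a(\cdot,Y)\|+\sqrt T\,\sup|\nabla a|\,\kappa'+\|\beta(\cdot,\Phi)\|<\sqrt K .
\]
This excludes $\theta<\tau$. Hence \eqref{good} implies $\sup_{t\le\tau}|Z_t|\le\kappa$.

\medskip
{\it Step 4: Choice of the parameters.} By \eqref{compr},
\begin{align*}
\int_{D_R}H\,dx&\le L^{1/2}\|J\beta\|_2\big(|D_R|^{1/2}+L^{1/2}\|m\|_2\big),\\
\int_{D_R}F\,dx&\le L\,\|J(b-a-\beta)\|_{L^1(Q_R)}+L^{1/2}\|J\|_{L^2(Q_R)}\Big(\int_{D_R}\int_0^\tau|e_t|^2\,dt\,dx\Big)^{1/2}.
\end{align*}
The last term tends to zero as $j\to\infty$, since $J$ is bounded. Estimating by Markov's inequality the set where \eqref{good} fails, we obtain \eqref{claim} with
\begin{align*}
S={}&|D_R\setminus G|+\frac{L\|a\|_2^2}{(\sqrt K-2)^2}+\frac{L^{1/2}}k\|J\beta\|_2\big(|D_R|^{1/2}+L^{1/2}\|m\|_2\big)\\
&+\frac{Le^k}{\kappa'}\|J(b-a-\beta)\|_{L^1(Q_R)} .
\end{align*}
This variable does not involve the sequence $(Y^j,\tau^j)$. The functions $a$, $\beta$ and $m$ are deterministic, so (iii) and \eqref{G} give
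\[
\E S\le C\Big(e^{K/2}\sigma+\frac1{(\sqrt K-2)^2}+\frac{C_a^{1/2}}k+\frac{e^kC_a^{1/2}\delta}{\kappa'}\Big),
\]
with $C=C(d,T,R,L,\|b\|_2)$. Choose first $K$, then $\sigma$ and $a$, then $k$, and finally $\delta$ and $\beta$. Neither $C_a$ nor $\kappa'$ depends on $\beta$, so we can achieve $\E S\le\kappa$.
\end{proof}

We now come to the main result.

\begin{theorem}\label{main}
Assume Hypotheses \ref{H1} and \ref{H2}. For every $\omega\in\Omega_1$ and every $u_0\in L^\infty(\R^d)$, equation \eqref{STE} has exactly one bounded weak solution along $\omega$.

Consequently, whatever the filtration, \eqref{STE} has exactly one adapted weak solution, and this solution is adapted to the completed filtration of $B$.
\end{theorem}

\begin{proof}
{\it Step 0: Two positive solutions.} Fix $\omega\in\Omega_1$. Existence is Theorem \ref{exist}. By linearity it suffices to show that a solution with $u_0=0$ and $|u|\le\frac12$ vanishes. The functions $w=1+\tilde u$ and $\bar w=1$ take values in $[\frac12,\frac32]$, and both solve
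\[
\partial_tw+\dive(\tilde b\,w)=w\dive\tilde b,\qquad w(0)=1 .
\]
Each construction below is carried out for both, and a bar refers to $\bar w$.

\medskip
{\it Step 1: Smoothing.} With standard spatial mollifiers $\varrho_j$, set
\[
w^j=w*\varrho_j,\qquad c^j=\frac{(w\tilde b)*\varrho_j}{w^j},\qquad q^j=\frac{(w\dive\tilde b)*\varrho_j}{w^j}.
\]
Then $\partial_tw^j+\dive(c^jw^j)=q^jw^j$, with $\frac12\le w^j\le\frac32$ and $q^j\le\gamma$. Moreover $c^j\to\tilde b$ in $L^2_{\loc}$ and $q^j\to\dive\tilde b$ in $L^1_{\loc}$. The fields $c^j$ belong to $L^1_tC^1_{\loc}$. Since $|c^j|\le3|\tilde b|*\varrho_j$, they have a common growth bound, and each grows at most linearly with a coefficient integrable in time. So $\dot y=c^j(s,y)$ has a global flow of diffeomorphisms $y^j_s$. Put
\[
\ell^j_s(x)=\exp\int_0^sq^j(r,y^j_r(x))\,dr .
\]
Liouville's formula gives $w^j(s,y^j_s)\det\nabla y^j_s=\ell^j_s$. Thus, for $f\ge0$,
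\begin{equation}\label{push}
\int w^j(s)f\,dx=\int f(y^j_s)\,\ell^j_s\,dx,\qquad\text{and}\qquad\ell^j_{s'}\le e^\Gamma\ell^j_s\quad\text{for }s\le s' .
\end{equation}

\medskip
{\it Step 2: Localization.} Fix $t$, a nonnegative $\vp\in C_c(\R^d)$, a large integer $R$ and $\eps\in(0,\frac12)$. Let $Y^j=y^j+B$. For $x\in D_R$ let $\tau^j(x)$ be the first time $s\le t$ at which $|Y^j_s|\ge R$ or $\ell^j_s\le\eps$, or $t$ if there is none. By \eqref{push}, condition \eqref{compr} holds with any $L\ge3/(2\eps)$. The error is $e^j_s=(c^j-\tilde b)(s,y^j_s)$, so $(Y^j,\tau^j)$ is an $(R,L)$-sequence. Let
\[
A_j=\{x:\ |Y^j_s(x)|\le R-1\text{ and }\ell^j_s(x)\ge2\eps\text{ for all }s\le t\}\subset D_R .
\]
Apply Lemma \ref{confine} to the measure $\ell^j_t\,dx$ restricted to $\{y^j_t\in\operatorname{supp}\vp\}$. By \eqref{push}, its marginals are at most $\frac32e^\Gamma dx$. If $\ell^j_s<2\eps$ for some $s\le t$, then $\ell^j_t\le2\eps e^\Gamma$. These two facts give
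\begin{equation}\label{tail}
\int_{\R^d\setminus A_j}\vp(y^j_t)\,\ell^j_t\,dx\le\eta(R)+2\eps e^\Gamma|D_R|\sup\vp,
\end{equation}
where $\eta(R)$ does not depend on $j$ or $\eps$ and tends to zero as $R\to\infty$.

\medskip
{\it Step 3: Passage to the limit.} Write $\nu^j=\tau^j\wedge\bar\tau^j$. By Theorem \ref{lagr}, $\sup_{s\le\nu^j}|y^j_s-\bar y^j_s|\to0$ in measure on $D_R$. Let $R'=R+\sup_s|B_s|$. For any continuous compactly supported $q$, condition \eqref{compr} then gives
\[
\limsup_j\int_{D_R}\int_0^{\nu^j}\big|q^j(s,y^j_s)-\bar q^j(s,\bar y^j_s)\big|\,ds\,dx\le2L\,\|\dive\tilde b-q\|_{L^1(Q_{R'})} .
\]
The right-hand side can be made arbitrarily small. As $\ell^j,\bar\ell^j\le e^\Gamma$, we conclude that $\sup_{s\le\nu^j}|\ell^j_s-\bar\ell^j_s|\to0$ in measure as well.

On $A_j$ we have $\tau^j=t$. Outside a subset of $A_j$ whose measure tends to zero, we therefore have $|\bar Y^j_s|<R$ and $\bar\ell^j_s>\eps$ for all $s\le\bar\tau^j$. This forces $\bar\tau^j=t$. Hence
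\[
\int_{A_j}\vp(y^j_t)\,\ell^j_t\,dx\le\int\vp(\bar y^j_t)\,\bar\ell^j_t\,dx+o(1).
\]
Combine this with \eqref{push} and \eqref{tail}, and let $j\to\infty$, then $\eps\to0$, then $R\to\infty$. We get $\int w(t)\vp\,dx\le\int\bar w(t)\vp\,dx$. The roles of $w$ and $\bar w$ are symmetric, so $w=\bar w$ and $u=0$.

\medskip
{\it Step 4: Adapted solutions.} By uniqueness and Theorem \ref{exist}, on $\Omega_1$ the whole sequence $u^n(t)$ converges weakly-$*$ to the solution $u(t)$. Since $u^n(t)$ depends only on $(B_s)_{s\le t}$, the limit is adapted to the completed filtration of $B$. By Lemma \ref{link}, $u$ is an adapted weak solution, and any other one coincides with it almost surely.
\end{proof}

\begin{theorem}\label{repr}
Assume Hypotheses \ref{H1} and \ref{H2}. There is an event $\Omega_2\subset\Omega_1$ of probability one on which, for every $t$, the maps $X^n_{t,0}$ converge locally in measure to a map $\Psi_t$ of compression at most $e^\Gamma$. For every $u_0\in L^\infty(\R^d)$ the solution is
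\[
u(t)=u_0\circ\Psi_t .
\]
For all $p<\infty$ it belongs to $C([0,T];L^p_{\loc})$, and $u^n(t)\to u(t)$ in $L^p_{\loc}$ for every $t$. In particular $f(u)$ is the solution with datum $f(u_0)$, for every continuous $f$.
\end{theorem}

\begin{proof}
{\it Step 1: A dense set of times.} Fix $t\in(0,T]$ with $t/T$ rational. On $[0,t]$ consider the drift $-b(t-s,x)$ and the Brownian motion $B_{t-s}-B_t$. The curves $s\mapsto X^n_{t,t-s}(x)$, stopped when they reach $\partial D_R$, form an $(R,L)$-sequence for these data whenever $L\ge e^\Gamma$. Apply Theorem \ref{lagr} to pairs of subsequences, and use Lemma \ref{confine} to let $R\to\infty$. Almost surely, $X^n_{t,0}$ is then a Cauchy sequence in measure on every ball. Let $\Omega_2$ be the part of $\Omega_1$ where this holds for all such $t$. At these times $u^n(t)$ converges in measure on every ball, for every $u_0$, by Lemma \ref{tools}(e).

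\medskip
{\it Step 2: All times.} Fix $\omega\in\Omega_2$. Solutions starting at a time $s$ are also unique, because the difference of two of them can be extended by zero to $[0,s]$. Let $\calS_{s,t}f$ be the value at time $t$ of the solution with datum $f$ at time $s$. It is the weak-$*$ limit of $f\circ X^n_{t,s}$. So $\calS_{s,t}$ is linear and order preserving, and
\[
(\calS_{s,t}f)^2\le\calS_{s,t}(f^2),\qquad\calS_{0,t}=\calS_{s,t}\calS_{0,s}.
\]
The defect $\Lambda_t=\calS_{0,t}(u_0^2)-u(t)^2$ is thus nonnegative, and for $s\le t$
\[
\Lambda_t=\calS_{s,t}\Lambda_s+\calS_{s,t}\big(u(s)^2\big)-\big(\calS_{s,t}u(s)\big)^2\ge\calS_{s,t}\Lambda_s\ge0 .
\]
By Step 1, $\Lambda_t=0$ on a dense set of times containing $T$. Letting $t\downarrow s$ in this set, weak-$*$ continuity gives $\Lambda_s=0$ for every $s$.

Hence both $u$ and $u^2$ are weakly-$*$ continuous, and both $u^n(t)\rightharpoonup u(t)$ and $u^n(t)^2\rightharpoonup u(t)^2$. This gives the strong continuity and the strong convergence. Taking $u_0=\arctan x_i$ and using Lemma \ref{confine}, we see that $X^n_{t,0}$ converges locally in measure for every $t$. The formula for $u$ follows from Lemma \ref{tools}(e).
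\end{proof}

We close the section by showing that square integrability cannot be relaxed. The example runs a variant of Depauw's construction \cite{Dep} so fast that the noise has no time to act. Moerschell and Sorella \cite{MS} proved the corresponding optimality for the advection-diffusion equation.

\begin{proposition}\label{sharp}
Let $d\ge2$. There is a divergence-free field $b\in\bigcap_{1\le p<2}L^p([0,T];L^\infty(\R^d))$ for which \eqref{STE} with $u_0=0$ has an adapted weak solution with $|u|=1$ almost everywhere.
\end{proposition}

\begin{proof}
For $k\ge1$ let $i_k=1$ if $k$ is odd and $i_k=2$ if $k$ is even. Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors, and put
\[
\zeta_k(x)=(-1)^{\lfloor2^kx_{i_k}\rfloor},\qquad t_k=T4^{-k}k^{-4},\qquad l_k=\tfrac12(t_k-t_{k+1}).
\]
On the first and second halves of $[t_{k+1},t_k]$ let $b$ equal, respectively, the shears
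\[
l_k^{-1}2^{-k-1}\one_{\{\zeta_k=-1\}}\,\mathbf e_{i_{k+1}}\qquad\text{and}\qquad l_k^{-1}2^{-k}\one_{\{\zeta_{k+1}=-1\}}\,\mathbf e_{i_k},
\]
and let $b=0$ after time $t_1$. Then $\dive b=0$, and for $1\le p<2$
\[
\int_0^T\|b(t)\|_\infty^p\,dt\le C\sum_k2^{-k(2-p)}k^{4(p-1)}<\infty .
\]
Without noise, the first shear transports $\zeta_{k+1}$ to $\zeta_{k+1}\zeta_k$, and the second transports this product to $\zeta_k$.

All these functions are periodic, and we take $L^1$ norms on the unit cube. On each half interval $\tilde b$ is also a shear. It has an explicit measure-preserving flow, and transport by this flow gives weak solutions. Let $M_k=\sup_{t\le t_k}|B_t|$. The resulting map differs from the noiseless one only where the transversal coordinate is within $M_k$ of $2^{-k-1}\mathbb Z$. So transport by $\tilde b$ from $t_{k+1}$ to $t_k$ is an $L^1$ isometry that sends $\zeta_{k+1}$ to within $\eps_k=2^{k+4}M_k$ of $\zeta_k$. Since $\E\eps_k\le Ck^{-2}$, we have $\sum_k\eps_k<\infty$ almost surely.

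Let $w^k$ be the solution on $[t_k,T]$ obtained by transporting $\zeta_k$. Then $\|w^{k+1}(t)-w^k(t)\|_{L^1}\le\eps_k$ for $t\ge t_k$. Hence $w^k$ converges to an adapted solution $w$ on $(0,T]$ with $|w|=1$ and $\|w(t_k)-\zeta_k\|_{L^1}\to0$. As $\zeta_k\rightharpoonup0$, the function $w$ satisfies \eqref{pathweak} with datum zero. By Lemma \ref{link}, $u(t,x)=w(t,x-B_t)$ is the required solution.
\end{proof}

\section{Application to stochastic differential equations}\label{secSDE}

We say that a solution of \eqref{SDE} has \emph{finite energy} if $\int_0^T|b(t,X_t)|^2\,dt<\infty$ almost surely. When the divergence is bounded on both sides, as in \cite{FNO}, the previous section produces a flow of such solutions.

\begin{corollary}\label{flow}
Assume Hypotheses \ref{H1} and \ref{H2}, and also $\dive b\ge-\gamma$. On $\Omega_2$ the flows $X^n_{0,t}$ converge, locally in measure and uniformly in $t$, to a family $X_t$ of solutions of \eqref{SDE}. Up to null sets of initial points, it is the only measurable family of solutions with compression bounded uniformly in $t$. The maps $X_t$ and $\Psi_t$ are inverse to each other almost everywhere. For almost every $x$, the process $X(x)$ is a strong solution with finite energy.
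\end{corollary}

\begin{proof}
The forward maps now have compression at most $e^\Gamma$. Stopped on $\partial D_R$, they form an $(R,L)$-sequence. Theorem \ref{lagr} and Lemma \ref{confine} give the convergence. By Lemma \ref{tools}(e), $b^n(t,X^n_{0,t})\to b(t,X_t)$ locally in measure in $(t,x)$. These functions are bounded in $L^2$ on the set of trajectories that stay in a given ball, so the limit solves \eqref{SDE} with finite energy. Any other family with bounded compression, stopped in the same way, is a constant $(R,L)$-sequence and therefore agrees with $X$. The inversion formulas pass to the limit by Lemma \ref{tools}(e). Finally, a subsequence of $X^n_{0,\cdot}$ converges for almost every $(x,\omega)$, which gives adaptedness.
\end{proof}

Finite energy alone turns out to imply uniqueness, from every starting point and without any hypothesis on $b$. The proof uses the following estimate. The system \eqref{moment} is that of \cite{BFGM}; what matters here is the choice of the weight.

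\begin{lemma}\label{weighted}
There is $\lambda=\lambda(d)>0$ with the following property. Let $c\in C_c^\infty(\R^{1+d};\R^d)$ have flow $\Phi$, let $f\in C_c^\infty(\R^d)$, and put $U_t=f\circ\Phi_{t,T}$. Then
\[
\int_0^T\!\!\int\E|\nabla U_t(x)|^2\,p_t(x)\,dx\,dt\le C(d,T,f)\,\E\exp\Big(\lambda\int_0^T|c|^2(t,B_t)\,dt\Big).
\]
\end{lemma}

\begin{proof}
The matrix $v(t,x)=\E[\nabla U_t(x)\otimes\nabla U_t(x)]$ is smooth and has Gaussian decay in $x$, together with its derivatives. The backward Kolmogorov equation for the pair $(\Phi,\nabla\Phi\,\xi)$ reads
\begin{equation}\label{moment}
\calL v+c\cdot\nabla v+v\,\nabla c+(\nabla c)^{\mathsf T}v=0,\qquad v(T)=\nabla f\otimes\nabla f .
\end{equation}
Define
\[
\Pi_t(x)=p_t(x)\,\E\Big[\exp\Big(\lambda\int_0^t|c|^2(s,B_s)\,ds\Big)\,\Big|\,B_t=x\Big]\ge p_t(x).
\]
It solves $\partial_t\Pi=\frac12\Delta\Pi+\lambda|c|^2\Pi$ for $t>0$, and $\log(\Pi_t/p_t)$ has bounded spatial derivatives. With $\alpha=1-\frac1{2d}$, the weight $\varpi=\Pi^\alpha$ satisfies
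\[
\partial_t\varpi-\tfrac12\Delta\varpi=\alpha\lambda|c|^2\varpi+\frac{1-\alpha}{2\alpha}\,\frac{|\nabla\varpi|^2}{\varpi}.
\]
Use $\calL|v|^2=|\nabla v|^2+2v:\calL v$, and integrate by parts in the terms of \eqref{moment} that contain $\nabla c$. This gives
\begin{align*}
\frac d{dt}\int|v|^2\varpi\,dx\ge{}&\int\Big(|\nabla v|^2\varpi+\alpha\lambda|c|^2|v|^2\varpi+\frac{1-\alpha}{2\alpha}|v|^2\frac{|\nabla\varpi|^2}\varpi\Big)dx\\
&-C_d\int|c|\,|v|\,\big(|\nabla v|\,\varpi+|v|\,|\nabla\varpi|\big)\,dx .
\end{align*}
By Young's inequality the right-hand side is nonnegative if $\lambda=\lambda(d)$ is large. Hence, by H\"older's inequality,
\[
\int|v(t)|^2p_t^\alpha\,dx\le\int|\nabla f|^4\,\Pi_T^\alpha\,dx\le C(d,f)\Big(\int\Pi_T\,dx\Big)^\alpha .
\]
The integral of $\Pi_T$ is the exponential moment in the statement, and it is at least $1$. Finally,
\[
\int\operatorname{tr}v(t)\,p_t\,dx\le\sqrt d\,\Big(\int|v(t)|^2p_t^\alpha\,dx\Big)^{1/2}\Big(\int p_t^{2-\alpha}\,dx\Big)^{1/2},
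\]
and the last factor equals $C_d\,t^{-1/8}$, which is integrable on $(0,T)$.
\end{proof}

\begin{theorem}\label{thmSDE}
Let $b:[0,T]\times\R^d\to\R^d$ be any Borel map and let $x\in\R^d$. Every continuous $\calF_t$-adapted solution of \eqref{SDE} with finite energy is adapted to the completed filtration of $B$. Any two such solutions are indistinguishable.
\end{theorem}

\begin{proof}
We may take $x=0$. It suffices to show, for each $f\in C_c^\infty(\R^d)$, that $f(X_T)$ is a function of $(B_t)_{t\le T}$ which is the same for all solutions with finite energy. The same argument then applies at every earlier time.

\medskip
{\it Step 1: Absolute continuity.} Stopping the drift when the energy reaches $K$ and using Lemma \ref{tools}(b), we get
\[
\PP(X\in\mathcal A)\le\PP\Big(\int_0^T|b(t,X_t)|^2dt\ge K\Big)+e^{K/2}\,\PP(B\in\mathcal A)^{1/2}.
\]
So the law of $X$ is absolutely continuous with respect to Wiener measure. It is carried by the set $\calE$ of paths $z$ with $\int_0^T|b(t,z_t)|^2dt<\infty$.

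\medskip
{\it Step 2: Truncation.} Let $\eps=1/(4\lambda)$ and $\eta\in(0,1)$, and set
\[
V=(\eps\eta)^{-1}|b|^2\one_{\{|b|>N\}},\qquad\xi=\exp\Big(-\int_0^TV(t,B_t)\,dt\Big).
\]
As $N\to\infty$, $\xi$ increases to $\one_\calE(B)$. Fix $N$ with $\E[\one_\calE(B)-\xi]\le\eta$, and define
\[
h(t,y)=\E\exp\Big(-\int_t^TV(r,W^{t,y}_r)\,dr\Big),\qquad\beta=b\,\one_{\{|b|>N,\ h\ge\eta\}},\qquad b'=b\,\one_{\{|b|\le N\}}+\beta .
\]
We have $|\beta|^2\le\eps Vh$. By the Markov property, writing $V_r=V(r,W^{t,y}_r)$,
\begin{equation}\label{kato}
\E\int_t^T|\beta|^2(r,W^{t,y}_r)\,dr\le\eps\,\E\int_t^TV_r\,e^{-\int_r^TV_s\,ds}\,dr\le\eps\qquad\text{for all }(t,y).
\end{equation}

Let $M_t$ be the continuous martingale $\E[\xi\,|\,B_s,\ s\le t]$. Almost surely, $M_t\le h(t,B_t)$ for almost every $t$. Optional stopping gives $\E[\xi;\ \inf_tM_t<\eta]\le\eta$. Therefore the set $\calE_\eta$ of paths along which $b=b'$ for almost every $t$ satisfies $\PP(B\in\calE\setminus\calE_\eta)\le2\eta$. By Step 1,
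\begin{equation}\label{Eeta}
\PP(X\notin\calE_\eta)\to0\qquad\text{as }\eta\to0 .
\end{equation}

\medskip
{\it Step 3: Smoothing.} By \eqref{kato}, $b'\in L^2(p_t\,dx\,dt)$. Restrict $b'$ to $\{|b|\le k,\ |x|\le k\}$, extend it by zero in time and mollify. A diagonal choice gives $c^n\in C_c^\infty$ with $c^n\to b'$ in $L^2(p_t\,dx\,dt)$. For the extension by zero, the bound \eqref{kato} holds for all real initial times, by the Markov property. It is preserved by restriction, by translation and, by Jensen's inequality, by mollification. So $c^n$ is the sum of a field bounded by $N$ and a field satisfying \eqref{kato}. By Lemma \ref{tools}(a),
\[
\E\exp\Big(\lambda\int_0^T|c^n|^2(t,B_t)\,dt\Big)\le2e^{2\lambda N^2T}.
\]
Let $\Phi^n$ be the flow of $c^n$, and put $U^n_t=f\circ\Phi^n_{t,T}$ and $k_n(t,y)=\E|\nabla U^n_t(y)|$. By Lemma \ref{weighted}, the functions $k_n$ are bounded in $L^2(p_t\,dx\,dt)$. Hence $\int_0^T(k_n|b'-c^n|)(t,B_t)\,dt\to0$ in $L^1(\Omega)$. By Step 1,
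\begin{equation}\label{inprob}
\int_0^T(k_n|b'-c^n|)(t,X_t)\,dt\to0\qquad\text{in probability.}
\end{equation}

\medskip
{\it Step 4: Conclusion.} The random field $\nabla U^n_t$ is independent of $\calF_t$. So for every stopping time $\tau\le T$,
\[
\E\int_0^\tau|\nabla U^n_t(X_t)|\,|b'-c^n|(t,X_t)\,dt=\E\int_0^\tau(k_n|b'-c^n|)(t,X_t)\,dt .
\]
Stop when the integral on the right reaches $\delta$. Using \eqref{inprob}, and then letting $\delta\to0$, we find that $\int_0^T|\nabla U^n_t(X_t)|\,|b'-c^n|(t,X_t)\,dt\to0$ in probability. On the event $\{X\in\calE_\eta\}$, Lemma \ref{tools}(c) gives
\[
f(X_T)-f(\Phi^n_{0,T}(0))=\int_0^T\nabla U^n_t(X_t)\cdot(b'-c^n)(t,X_t)\,dt .
\]
Thus $f(\Phi^n_{0,T}(0))\to f(X_T)$ in probability on this event. The variables $f(\Phi^n_{0,T}(0))$ are functions of $B$ constructed without reference to $X$. Letting $\eta\to0$ and using \eqref{Eeta} completes the proof.
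\end{proof}

\begin{remark}
In particular, every solution of \eqref{SDE} obtained from Girsanov's theorem is strong. For example, Novikov's condition $\E\exp(\frac12\int_0^T|b(t,x+B_t)|^2dt)<\infty$ already implies strong existence. The exponent $2$ is optimal here too. Luo and Zhao \cite{LuoZ} construct a drift with $|b(t,x)|\le Ct^{-1/2}$ for which \eqref{SDE}, started from the origin, has a weak solution but no strong one. Along that solution $\int_0^T|b(t,X_t)|^pdt<\infty$ for every $p<2$.
\end{remark}

\begin{remark}
Theorem \ref{thmSDE} says nothing about solutions of infinite energy. These can occur for the critical drifts of \cite{KM,Kry,LuoZ} when the starting point is singular, so those results are not contained in it. Likewise, the path-by-path theorem of \cite{BFGM} allows unbounded solutions, and divergences that are not bounded from above, in exchange for its much stronger integrability assumption on $b$.
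\end{remark}

\appendix
\section{Appendix}

We first list some classical facts in the form in which they were used.

\begin{lemma}\label{tools}
\begin{itemize}
\item[(a)] (Khasminskii's lemma.) Let $V\ge0$ and suppose that $\E\int_t^{s_1}V(r,W^{t,y}_r)\,dr\le\alpha<1$ for all $(t,y)\in[s_0,s_1]\times\R^d$. Then $\E\exp\int_t^{s_1}V(r,W^{t,y}_r)\,dr\le(1-\alpha)^{-1}$ for all such $(t,y)$.
\item[(b)] Let $X_t=x+\int_0^tv_s\,ds+B_t$, where $v$ is progressive and $\int_0^T|v_s|^2ds\le K$. Then $\PP(X\in\mathcal A)\le e^{K/2}\,\PP(x+B\in\mathcal A)^{1/2}$ for every Borel set of paths $\mathcal A$.
\item[(c)] (Alekseev--Gr\"obner formula.) Let $c$ be piecewise smooth in time and smooth in space, with bounded derivatives, and let $\Phi$ be its flow. Fix $\omega$, and let $Y_t=Y_0+\int_0^tv_s\,ds+B_t$ with $v\in L^1$. Then $t\mapsto\Phi_{t,r}(Y_t)$ is absolutely continuous on $[0,r]$, with derivative $\nabla\Phi_{t,r}(Y_t)\,(v_t-c(t,Y_t))$.
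\item[(d)] For $\chi\in C^1(\R^d)$ and all $y,z$,
\[
|\chi(y)-\chi(z)|\le C_d\,|y-z|\,\big(\mathcal M|\nabla\chi|(y)+\mathcal M|\nabla\chi|(z)\big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator, which is bounded on $L^2(\R^d)$.
\item[(e)] Let the maps $F_n$ have compression at most $L$ and converge locally in measure to $F$. Then $F$ has compression at most $L$, and $f_n\circ F_n\to f\circ F$ locally in measure whenever $f_n\to f$ locally in measure.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), expand the exponential and use the Markov property. For (b), let $Z=\exp(-\int v\cdot dB-\frac12\int|v|^2ds)$. Under $Z\,\PP$ the process $X$ is a Brownian motion started at $x$, and $\E Z^{-1}\le e^K$. Now apply the Cauchy--Schwarz inequality to $\one_{\mathcal A}(X)Z^{1/2}$ and $Z^{-1/2}$. For (c), write $\Phi_{t,r}(y)=\Theta_{t,r}(y-B_t)+B_r$, where $\Theta$ is the ordinary flow of $\tilde c$, and use $\partial_t\Theta_{t,r}+\nabla\Theta_{t,r}\,\tilde c=0$. Statement (d) is the usual pointwise inequality for Sobolev functions, see \cite{CDL}. Statement (e) follows from Fatou's lemma and Lusin's theorem.
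\end{proof}

The next estimate is an instance of the decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{LZ}
Let $I=[s_0,s_1]$, and let $F$ be smooth and compactly supported on $I\times\R^d$. Then
\[
\int_{\R^d}\E\sup_{t\in I}\Big|\int_t^{s_1}\partial_kF(r,x+B_r)\,dr\Big|^2dx\le C\,\|F\|^2_{L^2(I\times\R^d)} .
\]
\end{lemma}

\begin{proof}
Under $dx\otimes\PP$, both $W_r=x+B_r$ and $\hat W_r=W_{s_0+s_1-r}$ are Brownian motions on $I$ with Lebesgue initial law. The integral in the statement is the quadratic covariation of $F(\cdot,W)$ and $W^k$ on $[t,s_1]$. Comparing Riemann sums, it equals
\[
-\int_t^{s_1}F(r,W_r)\,dW^k_r-\int_{s_0}^{s_0+s_1-t}F(s_0+s_1-r,\hat W_r)\,d\hat W^k_r .
\]
Apply Doob's inequality and It\^o's isometry to each term, conditionally on the initial point of the corresponding Brownian motion.
\end{proof}

Finally, we prove a maximal regularity estimate with the heat kernel as a weight.

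\begin{lemma}\label{gauss}
Let $f$ be smooth and compactly supported on $[s_0,s_1]\times\R^d$, and let $\phi$ be the bounded solution of $\calL\phi=-f$ with $\phi(s_1)=0$. Then, for all $(t,y)\in[s_0,s_1]\times\R^d$,
\[
\E\int_t^{s_1}|\nabla^2\phi|^2(r,W^{t,y}_r)\,dr\le8\,\E\int_t^{s_1}|f|^2(r,W^{t,y}_r)\,dr .
\]
\end{lemma}

\begin{proof}
We may take $f$ scalar and $(t,y)=(0,0)$. Let $\|\cdot\|_r$ be the norm of $L^2(p_r\,dx)$, and set
\[
F=\nabla\phi-\int\nabla\phi\;p_r\,dx,\qquad\delta F=-\dive F+\frac{x\cdot F}r .
\]
Gaussian integration by parts and the Gaussian Poincar\'e inequality $\|F\|_r^2\le r\|\nabla F\|_r^2$ give
\[
\|\delta F\|_r^2=\frac1r\|F\|_r^2+\sum_{i,k}\int\partial_iF^k\,\partial_kF^i\,p_r\,dx\le2\|\nabla^2\phi\|_r^2 .
\]
Since $\calL\nabla\phi=-\nabla f$, we have
\begin{align*}
\frac d{dr}\|F\|_r^2&=\|\nabla^2\phi\|_r^2-2\int F\cdot\nabla f\,p_r\,dx=\|\nabla^2\phi\|_r^2-2\int f\,\delta F\,p_r\,dx\\
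&\ge\|\nabla^2\phi\|_r^2-2\sqrt2\,\|f\|_r\,\|\nabla^2\phi\|_r .
\end{align*}
The quantity $\|F\|_r$ vanishes at $r=s_1$ and tends to zero as $r\downarrow0$. Integrating in $r$ and using the Cauchy--Schwarz inequality gives the result.
\end{proof}

\end{document}
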